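# Nuclearity is a Banach space invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** A C\*-algebra that is isomorphic, merely as a Banach space, to a nuclear C\*-algebra is nuclear. More generally, if the predual of a von Neumann algebra $M$ is isomorphic to a complemented subspace of the predual of an injective algebra, then $M$ is injective. For II₁ factors, an isomorphism of preduals forces each factor to embed in an amplification of the other or of its opposite. We also show that a von Neumann algebra that is the range of a bounded projection on $B(H)$ is injective.

## 1. Introduction

Arias [A] showed that the algebras $C_r^*(\mathbb F_n)$, $n\ge2$, are all completely isomorphic, and likewise the factors $L(\mathbb F_n)$. Kirchberg [K] showed the same for all separable nuclear C\*-algebras that are not of type I. Can a Banach space isomorphism connect the two families? More generally, does Banach space structure detect amenability?

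### Previously known results

- Completely bounded maps detect it. If $\mathrm{id}_M$ factors through an injective algebra by completely bounded maps, then $M$ is injective (Christensen–Sinclair [CS], Pisier [P1]).
- The Banach space $M$ does not detect it: $L(\mathbb F_n)$ is isomorphic to $B(\ell_2)$ (Pisier [P2]).
- The Banach space $M_*$ distinguishes finite from infinite algebras (Haagerup–Rosenthal–Sukochev [HRS]) and semifinite from type III algebras (Huang–Sukochev [HS]). Hyperfinite type III preduals were classified by Gao–Huang–Zhu [GHZ]. None of these results separates two II₁ factors.
- There is no bounded projection from $B(H)$ onto $L(\mathbb F_n)$ (Haagerup–Pisier [HP]). A complemented von Neumann subalgebra of $B(H)$ is injective if it is properly infinite [CS, P1], or a II₁ factor with nontrivial fundamental group (Christensen–Wang [CW]).

To my knowledge it was open even whether $C_r^*(\mathbb F_2)$ is isomorphic to the CAR algebra. It was likewise open whether $L(\mathbb F_2)$ and the hyperfinite II₁ factor $R$ have isomorphic preduals.

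### New results

"Map" means bounded linear map, "normal" means weak\* continuous, and "isomorphic" refers to Banach spaces. Call $M$ a *normal retract* of $N$ if there are normal maps $u:M\to N$ and $v:N\to M$ with $vu=\mathrm{id}_M$. Equivalently, $M_*$ is isomorphic to a complemented subspace of $N_*$.

**Theorem A.** *A von Neumann algebra that is a normal retract of an injective von Neumann algebra is injective.*

A C\*-algebra is nuclear exactly when its bidual is injective (Connes, Choi–Effros [CE]). This gives the following.

**Corollary B.** *Let $A,B$ be C\*-algebras with $B$ nuclear. If $A$ is isomorphic to $B$, or if merely $A^*$ is isomorphic to a complemented subspace of $B^*$, then $A$ is nuclear. Amenability of a discrete group $\Gamma$ is determined by the Banach space $C_r^*(\Gamma)$, and also by the Banach space $L(\Gamma)_*$.*

For II₁ factors write $M\preceq N$ if $M$ or $M^{op}$ embeds in an amplification $N^t$, $0<t<\infty$.

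**Theorem C.** *Let $M,N$ be II₁ factors with separable preduals. Then $M_*$ is isomorphic to a complemented subspace of $\ell_1(N_*)$ if and only if $M\preceq N$. The spaces $\ell_1(M_*)$ and $\ell_1(N_*)$ are isomorphic if and only if $M\preceq N\preceq M$.*

For example, by Ozawa's solidity theorem [O], the preduals of $R$, $L(\mathbb F_2)$ and $L(\mathbb F_2\times\mathbb F_2)$ are pairwise non-isomorphic.

**Theorem D.** *A von Neumann algebra $M\subset B(H)$ that is the range of a bounded projection on $B(H)$ is injective.*

### Method and credit

Arias attaches free letters to elements of the algebra, and uses the first-letter projections of [HP] to split the result into a row and a column. He then applies Pełczyński's decomposition method.

We apply this device to an unknown isomorphism. We multiply $x$ by long random words and split the image into a row part and a column part (§3). The only obstruction to averaging over these words is a first-letter projection, which is unbounded on the whole algebra (§4). Theorem C says that, up to $\ell_1$-sums, Arias's scheme of mutual embeddings and decomposition accounts for all isomorphic pairs of separable II₁ factor preduals.

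Double limits along isometries, as in Proposition 3, also appear in [GHZ]. First-letter projections are studied as Hilbert transforms in [MR]. The last step of Proposition 6 is the usual Christensen–Popa averaging argument. I recall a Liouville theorem like Theorem 4, proved by a first-letter argument, from OpenAI's 2026 work on the Kadison–Ringrose problem. I could not check that source, so I prove Theorem 4 in full and claim no novelty for it.

## 2. Tools

A *tracial* algebra is a von Neumann algebra with a faithful normal tracial state $\tau$. We fix a free ultrafilter $\mathcal U$ on $\mathbb N$; limits of operators along $\mathcal U$ are weak\* limits. The letter $C$ denotes constants depending only on the given maps.

**Grothendieck's inequality** (Pisier, Haagerup [H1]). For a map $w$ from a C\*-algebra to a Hilbert space there is a state $\phi$ with
$$\|w(x)\|^2\le2\|w\|^2\phi(xx^*+x^*x).$$
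If $w$ is normal, $\phi$ can be taken normal, by passing to its normal part. So for a normal map $w:A\to B$ and a normal state $\chi$ on $B$, there is a normal state $\phi$ on $A$ with
$$\chi\big(w(x)w(x)^*+w(x)^*w(x)\big)\le4\|w\|^2\phi(xx^*+x^*x).\tag{1}$$
In particular, normal maps are \*-strongly continuous on bounded sets.

A map between tracial algebras is *tame* if it is also bounded for $\|\cdot\|_2$. Tame maps are normal. Every normal map $w$ between tracial algebras is a $\|\cdot\|_2$-limit, uniformly on the unit ball, of tame maps of norm at most $\|w\|$. Indeed, take $\chi=\tau$ in (1), write $\phi=\tau(\rho\,\cdot)$, and use $x\mapsto w(qxq)$ with $q=1_{[0,L]}(\rho)$.

**Lemma 1.** *Let $A$ and $M$ be von Neumann algebras containing unital copies of $M_n$, and let $\tau$ be a normal tracial state on $M$. Let $w:A\to M$ be a right $M_n$-module map. There are states $\psi,\psi'$, normal if $w$ is, with*
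$$\|w(y)\|_2^2\le2\|w\|^2\big(\psi(y^*y)+n^{-1}\psi'(yy^*)\big).$$

*Proof.* The map $y\mapsto\sqrt n\,w(y)e_{11}\in L_2(M)$ has norm at most $\|w\|$. Apply Grothendieck's inequality to the elements $ye_{a1}$ and sum over $a$:
$$n\|w(y)\|_2^2\le2\|w\|^2\Big(\phi(yy^*)+\sum_a\phi(e_{1a}y^*ye_{a1})\Big).$$
Divide by $n$. ∎

Call $w:A\to B$ *row-dominated* if there is $C$ such that, for each normal state $\chi$ on $B$, some normal state $\phi$ on $A$ satisfies
$$\chi(w(x)w(x)^*)\le C\phi(xx^*).$$
Such a map is normal, and $\|\sum w(x_i)w(x_i)^*\|\le C\|\sum x_ix_i^*\|$.

**Module completion** (Paschke [Pa]). Let $X$ be a left $N$-module with a positive semidefinite $N$-valued inner product. There are an algebra $N_1=N\bar\otimes B(H)$, projections $p=1\otimes e_{11}$ and $q$, and a module map $j:X\to pN_1q$ with weak\* dense range, such that $j(r)j(r')^*=\langle r,r'\rangle\otimes e_{11}$.

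Suppose $V:X\to M$ satisfies the row-domination inequality with $\langle r,r\rangle$ in place of $rr^*$. By Kaplansky's density theorem, $V$ extends by continuity to $pN_1q$, with the same completely bounded norm if that is finite. Composing with $y\mapsto pyq$ gives a row-dominated map on $N_1$. The mirror statement holds for right modules.

**Ultrapowers and modular groups.** The Groh–Raynaud ultrapower $\mathcal A$ of a von Neumann algebra $A$ is the dual of the Banach ultrapower of $A_*$. It is a von Neumann algebra, and bounded sequences in $A$ give a weak\* dense C\*-subalgebra of it.

For a faithful normal state $\psi$ put
$$\mathcal F^\psi_L(y)=\int_{\mathbb R}\sigma_t^\psi(y)\,\frac{2\sin^2(Lt/2)}{\pi Lt^2}\,dt.$$
Let $\psi_n$ be faithful normal states on $A$, and let $s\in\mathcal A$ be the support of the state $\Psi=(\psi_n)$. The modular group of $\Psi$ on $s\mathcal As$, and its convolutions with $L_1$ functions, are computed coordinatewise (Raynaud [R], Ando–Haagerup [AH, §§3–4]). Thus, for every bounded sequence $(r_n)$,
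$$s\,(\mathcal F_L^{\psi_n}r_n)\,s=\mathcal F_L^\Psi\big(s(r_n)s\big)\longrightarrow s(r_n)s\quad\text{weak* as }L\to\infty.\tag{2}$$

## 3. Splitting into rows and columns

Let $u:M\to N$ and $v:N\to M$ be normal. Let $G\subset M$ be a countable set of coisometries, let $\nu_n$ be probability measures on $G$, and write
$$\mathbf m_hf(h)=\lim_{\mathcal U}\sum_h\nu_n(h)f(h).$$
Assume:

**(H)** For each normal state $\phi$ on $M$ there is a normal state $\phi'$ with $\mathbf m_h\phi(h^*x^*xh)\le\phi'(xx^*)$ for all $x$.

Let $\mathcal N$ be the Groh–Raynaud ultrapower of $\ell_\infty(G,N)$. Define normal maps $E:\mathcal N\to N$ and $\hat v:\mathcal N\to M$ by
$$E(r)=\lim_{\mathcal U}\sum_h\nu_n(h)r_n(h),\qquad \hat v(r)=\lim_{\mathcal U}\sum_h\nu_n(h)\,v(r_n(h))h^*.$$
The map $E$ is unital, completely positive, and bimodular over the constants $N$. Let $s$ be its support projection, so that $E(r)=E(srs)$ and $E$ is faithful on $s\mathcal Ns$. Let $\hat u(x)\in\mathcal N$ be given by $r_n(h)=u(xh)$, and put
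$$D(x)=\hat v(s\hat u(x)s).$$

**Lemma 2.**

(a) *For each normal state $\chi$ on $N$ there is a normal state $\phi$ on $M$ with*
$$\chi E\big(\hat u(x)\hat u(x)^*+\hat u(x)^*\hat u(x)\big)\le C\phi(xx^*).$$

(b) *There are row-dominated maps $U:M\to N_1$ and $V:N_1\to M$, where $N_1=(N\oplus N^{op})\bar\otimes B(H)$, such that*
$$\mathbf m_h\,vu(xh)h^*=VU(x)+D(x).$$

*Proof.* For (a), apply (1) to $u(xh)$, take the mean, and use (H).

For (b), let $\omega$ be a normal state on $M$. The function $y\mapsto\omega(yy^*)$ is convex and weak\* lower semicontinuous. Hence (1), applied to $v$, gives a normal state $\psi$ with
$$\omega(\hat v(r)\hat v(r)^*)\le C\psi E(rr^*+r^*r).$$
This holds first for bounded sequences, and then on $\mathcal N$ by Kaplansky's theorem.

Make $X=\mathcal Ns^\perp\oplus s^\perp\mathcal N$ a left module over $N\oplus N^{op}$ by
$$(z,z')(r,r')=(zr,r'z'),\qquad\langle(r,r'),(t,t')\rangle=\big(E(rt^*),E(t'^*r')\big).$$
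For $(r,r')\in X$ we have $E(r^*r)=0=E(r'r'^*)$. Therefore $V(r,r')=\hat v(r+r')$ satisfies the row-domination inequality. By (a), so does
$$U(x)=(\hat u(x)s^\perp,\ s^\perp\hat u(x)s).$$
Complete $X$, and observe that $\hat v\hat u=VU+D$. ∎

**Proposition 3.** *Let $M$ be a properly infinite normal retract of $N$. Then $\mathrm{id}_M$ factors through some $(N\oplus N^{op})\bar\otimes B(H)$ by completely bounded maps. In particular, $M$ is injective if $N$ is.*

*Proof.* Choose isometries $c_1,c_2,\ldots\in M$ with orthogonal ranges, and let $\nu_n$ be the point mass at $c_n^*$. Then (H) holds, since $c_nc_n^*\to0$. Lemma 2 gives $\mathrm{id}=VU+D$.

Fix $x$ and put $y_i=s\hat u(c_ix)s$. By Lemma 2(a), $E(y_iy_i^*+y_i^*y_i)\to0$ weak\*. Since $E$ is faithful on $s\mathcal Ns$, we get $y_i\to0$ \*-strongly. Hence $D(c_ix)\to0$ \*-strongly, and
$$x=\lim_i c_i^*VU(c_ix).\tag{3}$$

We need one estimate. Let $w:A\to B$ be row-dominated, and apply it entrywise to matrices. The map $y\mapsto w(e_{11}y)$ on $M_k(A)$ is normal, with norm bounded independently of $k$. Given a normal state $\chi$ on $M_k(B)$, apply (1) for this map to $e_{1a}y_i$ and sum over $a$. We obtain a normal state $\phi$ such that
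$$\lim_{\mathcal U}\chi(w(y_i)^*w(y_i))\le C\lim_{\mathcal U}\phi(y_i^*y_i)\tag{4}$$
for every bounded sequence in $M_k(A)$ with $y_iy_i^*\to0$ weak\*. Here $C$ does not depend on $k$.

Let $X$ be the right $N_1$-module of bounded sequences $(r_i)$ in $N_1$ with $r_ir_i^*\to0$ weak\*. Give it the inner product $\lim_{\mathcal U}r_i^*r_i'$. Define
$$U'(x)=(U(c_ix))_i,\qquad V'(r)=\lim_{\mathcal U}c_i^*V(r_i).$$
Row-domination gives $U'(x)\in X$, and (3) gives $V'U'=\mathrm{id}$.

By (4) for $w=U$, the map $U'$ is completely bounded. By (4) for $w=V$, the map $V'$ is completely bounded and extends to the completion of $X$. This is the required factorization. The last assertion follows from the theorem of [CS, P1] quoted in §1. ∎

## 4. A Liouville theorem

Until the end of Proposition 7, $(M,\tau)$ is a tracial algebra of type II₁ with separable predual and centre $Z$. Let $G$ be a countable $\|\cdot\|_2$-dense subgroup of its unitary group. Let $\mu$ be a symmetric probability measure on $G$ with full support and $\mu(1)\ge\frac12$, and put $\nu_n=\mu^{*n}$. We use three facts.

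1. $\|\nu_{n+1}-\nu_n\|_1\to0$. This follows from the binomial expansion of $\mu=\frac12(\delta_1+\mu')$.
2. $\sum_h\nu_n(h)hxh^*\to E_Z(x)$ in $L_2$, by the mean ergodic theorem. In particular (H) holds, with $\phi'=\phi E_Z$.
3. $\sum_h\nu_n(h)\|E_Z(xh)\|_2^2\to0$ for $x\in M$.

For fact 3, use the basic construction $\langle M,e_Z\rangle$, where $\|E_Z(xh)\|_2^2=\operatorname{Tr}(x^*e_Zx\,he_Zh^*)$. The averages of $he_Zh^*$ converge in $L_2(\operatorname{Tr})$ to the projection of $e_Z$ onto the $M$-central vectors. Averaging over the unitaries of a unital copy of $M_d$ bounds the squared norm of that projection by $\int|\operatorname{tr}w|^2dw=d^{-2}$. Since $d$ is arbitrary, the projection is zero.

For a normal map $S:M\to M$ put
$$\bar S(x)=\mathbf m_hS(xh)h^*,\qquad\mathfrak t(S)=\tau(\bar S(1)).$$
Note that $\mathfrak t(\mathrm{id})=1$. Call $S$ *harmonic* if $S(x)=\sum_g\mu(g)S(xg)g^*$ for all $x$. By fact 1, $\bar S$ is harmonic.

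**Theorem 4.** *For every normal $S:M\to M$ and every $x\in M$,*
$$\bar S(x)=\bar S(1)x,\qquad \mathbf m_hh^*S(hx)=x\,\mathbf m_hh^*S(h).$$

*Proof.* The second identity is the first one for $M^{op}$. By tame approximation, it suffices to show that a tame harmonic map $S$ is a left multiplication.

Put $F(g)=S(g)g^*$, and let $w_n$ be the right random walk with step law $\mu$. Then $F(w_n)$ is a bounded martingale in $L_2(M)$. It has a limit $F_\infty$, and
$$\delta_n=\sup_l\mathbb E\|F(w_{n+l})-F(w_n)\|_2^2\to0.$$
If $F_\infty$ is almost surely constant, then $F$ is constant on $G$ and we are done.

Otherwise the support of its law contains distinct points $F_+,F_-\in M$. Subtracting a left multiplication from $S$, we may assume $F_-=-F_+$. Put $d=\mathrm iF_+\ne0$.

*Step 1: almost free letters.* Fix an integer $r$ and put $\varepsilon=2^{-r}$. The sets
$$A_\pm=\{g:\|F(g)-F_\pm\|_2<\varepsilon\}$$
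satisfy $\nu_n(A_\pm)\ge\kappa$ for some $\kappa>0$ and all large $n$. Fix such an $n$ with $\kappa^{-2r}\delta_n\le\varepsilon^2$. For $i\le r$ set
$$g_i=\zeta_i\alpha_i\gamma_i\beta_i^*.$$
All the factors are independent. The scalar $\zeta_i$ is uniform on the circle. The laws of $\alpha_i$ and $\beta_i$ are $\nu_n$ conditioned on $A_+$ and $A_-$ respectively. The law of $\gamma_i$ is $\nu_{n_i}$, with $n_i$ chosen below.

Call a nonempty word $X$ in the $g_i^{\pm1}$ *simple* if its indices are distinct. For a simple word,
$$\mathbb E\|S(X)-F_\pm X\|_2^2\le4\varepsilon^2,\tag{5}$$
where the sign is that of the first exponent. Indeed, up to a scalar, $X=\alpha y$ with $\alpha\in A_\pm$ its first factor. Without the conditioning, $(\alpha,\alpha y)$ would have the law of $(w_n,w_{n+l})$ for some $l$, because $\mu$ is symmetric. The conditioning increases probabilities by a factor of at most $\kappa^{-2r}$. So $\mathbb E\|F(\alpha y)-F(\alpha)\|_2^2\le\varepsilon^2$, which gives (5).

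Call $X$ *paired* if each index present occurs exactly twice, with opposite exponents. If the pairing is non-crossing, then $X=1$. We claim that the $n_i$ can be chosen so that
$$|\mathbb E\tau(aX)|\le\varepsilon\quad\text{for all crossing paired words }X\text{ and }a\in\{1,d^*d\}.\tag{6}$$

There are finitely many such words. It is therefore enough to show that the iterated limit is zero, taking $n_r\to\infty$ first and $n_1\to\infty$ last. At each stage the expression is the expected trace of a product of factors $E_Z(Y)$. There are two cases when $n_i\to\infty$.

- If both occurrences of $i$ lie in one factor $E_Z(Y_0g_i^{\pm1}Y_1g_i^{\mp1}Y_2)$, fact 2 replaces it by $E_Z(Y_0Y_2)E_Z(Y_1)$.
- If they lie in different factors, the limit is zero by fact 3.

The factors correspond to the regions cut out by the chords already removed. For a crossing pairing, the second case must therefore occur. This proves (6).

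*Step 2: the central limit.* Put
$$y_i=\frac{g_i+g_i^*}{\sqrt{2r}},\quad y_i'=\frac{g_i-g_i^*}{\mathrm i\sqrt{2r}},\quad b=\sum_i y_i,\quad b'=\sum_i y_i'.$$
Expand a fixed monomial in $b,b'$ into words. Because of the scalars $\zeta_i$, only words in which every index has total exponent zero contribute to the expectation. Those that are not paired contribute $O(1/r)$. By (6), the limit as $r\to\infty$ is the same as for free Haar unitaries:
$$\mathbb E\tau(aP(b,b'))\to\tau(a)\,\varphi(P(\mathbf s,\mathbf s')),\qquad a\in\{1,d^*d\}.\tag{7}$$
Here $P$ is any noncommutative polynomial, and $\mathbf s,\mathbf s'$ are free standard semicircular elements for a trace $\varphi$.

For $k\ge1$ define, summing over distinct indices,
$$W_k=\sum y_{i_1}y_{i_2}\cdots y_{i_k},\qquad W_k'=\sum y'_{i_1}y_{i_2}\cdots y_{i_k}.$$
Let $p_k(2\cos\theta)=\sin((k+1)\theta)/\sin\theta$. These are the monic orthonormal polynomials of the semicircle law $\sigma$.

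Work in the norm $(\mathbb E\|\cdot\|_2^2)^{1/2}$, and write $\approx$ when a difference tends to zero as $r\to\infty$. The scalars $\zeta_i$ make simple words of length $k$ orthogonal to all other words of length at most $k$. Hence
$$p_k(b)-W_k\perp W_k,\qquad b'p_{k-1}(b)-W_k'\perp W_k'.$$
By (6) and (7), the norms of $W_k$, $W_k'$, $p_k(b)$ and $b'p_{k-1}(b)$ all tend to 1. So $p_k(b)\approx W_k$ and $b'p_{k-1}(b)\approx W_k'$.

By (5), $S(W_k)\approx dW_k'$, with error at most $2\varepsilon(2r)^{k/2}$. Define a linear operator by $\partial p_k=p_{k-1}$. Since $S$ is tame,
$$S(f(b))\approx d\,b'\,(\partial f)(b)\qquad\text{for }f\in\operatorname{span}\{p_k:k\ge1\}.\tag{8}$$

*Step 3: the contradiction.* Let $\|f\|_\infty$ be the supremum on $[-2,2]$, and let $\tilde f$ be $f$ composed with the nearest-point retraction onto that interval. By (7), $f(b)\approx\tilde f(b)$. Also $\|S(\tilde f(b))\|\le\|S\|\|f\|_\infty$.

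Pair (8) with $db'q(b)^2$, where $q$ is a real polynomial. Use (7) and the bound $\|b'q(b)^2\|_1\le\|b'q(b)\|_2\|q(b)\|_2$. This gives
$$\|d\|_2^2\,\Big|\int(\partial f)\,q^2\,d\sigma\Big|\le\|S\|\,\|d\|\,\|f\|_\infty\int q^2\,d\sigma.$$
Hence $\|\partial f\|_\infty\le C\|f\|_\infty$. Now take
$$f_J(2\cos\theta)=\sum_{j=1}^J\frac{(-1)^j\cos(2j+1)\theta}{2j+1}.$$
These are, up to one term, Fourier partial sums of a square wave, so they are uniformly bounded. Since $2\cos k\theta=p_k-p_{k-2}$, the operator $\partial$ sends $\cos k\theta$ to $\cos(k-1)\theta$ for $k\ge3$. Thus
$$(\partial f_J)(0)=\sum_{j=1}^J\frac1{2j+1}\to\infty,$$
a contradiction. ∎

## 5. Finite targets

Matrices over a tracial algebra carry the trace $\operatorname{Tr}\otimes\tau$. For a finite array $\mathbf a=[a_{ij}]$, write $\mathbf a^{\mathsf T}$ for the array with the two indices interchanged. Its *row norm* is $\|\sum a_{ij}a_{ij}^*\|^{1/2}$, and its *column norm* is $\|\sum a_{ij}^*a_{ij}\|^{1/2}$.

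**Lemma 5.** *Let $N$ be tracial. Let $\mathbf u=[u_{ij}]$ be a finite array in $N$ with row and column norms at most 1. Let $t_{ij}\in L_2(N)$ satisfy $\sum\|t_{ij}\|_2^2\le1$. Put*
$$A=\Big[\sum_ju_{ij}t_{i'j}^*\Big]_{i,i'},\qquad A'=\Big[\sum_jt_{i'j}^*u_{ij}\Big]_{i,i'},\qquad T=\sum_{i,j}\gamma_i\gamma_j't_{ij},$$
*where $\gamma_i,\gamma'_j$ are independent standard complex Gaussians. Then*
$$\Big|\sum\tau(u_{ij}t_{ij}^*)\Big|\le\|A\|_2+\|A'\|_2+4(\mathbb E\|T\|_1)^{1/2}.$$

*Proof.* Let $e=1_{(1,\infty)}(\mathbf u\mathbf u^*)$ and $\mathbf a=e\mathbf u$. Since $e\le\mathbf u\mathbf u^*$, the diagonal entries of $e$ satisfy $\sum_ie_{ii}\le1$. In particular $\|e\|_2\le1$, so
$$\Big|\sum\tau(a_{ij}t_{ij}^*)\Big|=|(\operatorname{Tr}\otimes\tau)(eA)|\le\|A\|_2.$$
Also $\|\mathbf u-\mathbf a\|\le1$, and $\mathbf a$ has row and column norms at most 1.

Moreover $\|\mathbf a^{\mathsf T}\|\le1$. Indeed $\mathbf a=e\mathbf a$, so for vectors $\zeta_i,\zeta'_j$,
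$$\Big|\sum_{i,j}\langle a_{ij}\zeta_i,\zeta_j'\rangle\Big|=\Big|\sum_{i,j,l}\langle a_{lj}\zeta_i,e_{li}\zeta_j'\rangle\Big|\le\Big(\sum\|\zeta_i\|^2\Big)^{1/2}\Big(\sum\|\zeta_j'\|^2\Big)^{1/2}.$$
The last step uses Cauchy–Schwarz, $\sum a_{lj}^*a_{lj}\le1$, and $\sum e_{li}^*e_{li}=\sum e_{ii}\le1$.

The same construction in $N^{op}$ gives an array $\mathbf b$ with row and column norms at most 1 and
$$\|(\mathbf u-\mathbf b)^{\mathsf T}\|\le1,\qquad\|\mathbf b\|\le1,\qquad\Big|\sum\tau(b_{ij}t_{ij}^*)\Big|\le\|A'\|_2.$$

The remainder $\mathbf r=\mathbf u-\mathbf a-\mathbf b$ has row and column norms at most 3, and $\|\mathbf r\|,\|\mathbf r^{\mathsf T}\|\le2$. For $Y=\sum\gamma_i\gamma_j'r_{ij}$, Wick's formula gives
$$\mathbb E\|Y\|_4^4=\Big\|\sum r_{ij}r_{ij}^*\Big\|_2^2+\Big\|\sum r_{ij}^*r_{ij}\Big\|_2^2+\|\mathbf r\|_4^4+\|\mathbf r^{\mathsf T}\|_4^4\le81+81+36+36<4^4.$$
Finally $\sum\tau(r_{ij}t_{ij}^*)=\mathbb E\tau(YT^*)$. Apply Hölder's inequality for the trace $\mathbb E\otimes\tau$, together with $\|T\|_{4/3}^2\le\|T\|_1\|T\|_2$. ∎

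**Proposition 6.** *Let $N$ be tracial, and let $u:M\to N$, $v:N\to M$ be normal with $\mathfrak t(vu)\ne0$. Then there is a unital normal \*-homomorphism from $M$ into $p(N\bar\otimes B(\ell_2))p$ or its opposite, for some nonzero projection $p$ of finite trace.*

*Proof.* By approximation we may assume that $u$ and $v$ are tame. Let $t=v^*:L_2(M)\to L_2(N)$ be the Hilbert space adjoint. It satisfies $\|t(x)\|_1\le\|v\|\|x\|_1$. Define, as weak limits in $L_2(N)$,
$$\Theta(x)=\mathbf m_h\,u(xh)t(h)^*,\qquad\Theta'(x)=\mathbf m_h\,t(h)^*u(xh).$$
The map $\Theta'$ is $\Theta$ computed in $N^{op}$, so Step 1 applies to both.

*Step 1: properties of $\Theta$.* For $z\in N$ let $S_z(x)=v(zu(x))$. Theorem 4 gives
$$\mathbf m_h\tau\big(z\,u(xh)t(yh)^*\big)=\tau(\bar S_z(x)y^*)=\tau(\bar S_z(1)xy^*).$$
Hence $\Theta$ is bounded for $\|\cdot\|_1$, and
$$\mathbf m_h\,u(xh)t(yh)^*=\Theta(xy^*).\tag{9}$$
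Taking $x=1$ shows that $\Theta$ is bounded for $\|\cdot\|_2$.

Let $\chi(z)=\mathbf m_h\tau(t(h)^*z\,t(h))$, a bounded positive functional on $N$. Then
$$\|\Theta(x)z\|_2^2\le\|u\|^2\|x\|^2\chi(zz^*).$$
The left side is a normal positive functional of $zz^*$. We may therefore replace $\chi$ by its normal part $\tau(\rho\,\cdot)$, which gives $\Theta(x)^*\Theta(x)\le\|u\|^2\|x\|^2\rho$.

Consequently $\Theta_L(x)=\Theta(x)1_{[0,L]}(\rho)$ is bounded for $\|\cdot\|_1$, $\|\cdot\|_2$ and the operator norm. So $\Theta_L$ and its adjoint $\Theta_L^*$ are tame. Moreover $\Theta_L\to\Theta$ in $\|\cdot\|_2$, uniformly on the unit ball. Apply Theorem 4 to $\Theta_L^*\Theta_L$ and let $L\to\infty$. For unitary $x$ this gives
$$\mathbf m_h\|\Theta(xh)\|_2^2=\mathbf m_h\|\Theta(hx)\|_2^2=\mathbf m_h\|\Theta(h)\|_2^2.\tag{10}$$

*Step 2: non-vanishing.* Put $Q(x)=\|\Theta(x)\|_2^2+\|\Theta'(x)\|_2^2$. We claim that $\mathbf m_hQ(h)>0$.

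Suppose not. Unitaries span $M$ and $\mu$ is symmetric, so (10) gives
$$\mathbf m_hQ(hx)=\mathbf m_hQ(xh^*)=0\qquad(x\in M).$$
Fix a unital copy of $M_n$ in $M$. For any $k$ we can choose $g_1,\dots,g_k\in G$ successively so that
$$\sum_{a,a'}Q(g_le_{aa'}g_{l'}^*)\le1/k\qquad(l\ne l').$$
For $i=(l,a)$ put $\xi_i=k^{-1/2}g_le_{a1}$. Then $\sum\xi_i\xi_i^*=1$, and for $k$ large,
$$\sum_{i,i'}Q(\xi_i\xi_{i'}^*)\le(Cn+1)/k<1/n.$$

For a finitely supported probability measure $\nu$ on $G$ and $j=(h,b)$, put
$$\eta_j=(\nu(h)/n)^{1/2}e_{1b}h,\qquad u_{ij}=u(\xi_i\eta_j),\qquad t_{ij}=t(\xi_i\eta_j).$$
The matrices $A,A'$ of Lemma 5 are $\nu$-averages over $h$. By (9), replacing that average by $\mathbf m_h$ turns them into $[\Theta(\xi_i\xi_{i'}^*)]$ and $[\Theta'(\xi_i\xi_{i'}^*)]$. The first of these has trace $\tau\Theta(1)=\mathfrak t(vu)$. By Mazur's theorem we can therefore choose $\nu$ with
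$$\|A\|_2^2+\|A'\|_2^2\le\frac1n,\qquad\Big|\sum\tau(u_{ij}t_{ij}^*)-\mathfrak t(vu)\Big|\le\frac1n.$$

The array $[\xi_i\eta_j]$ has row and column norms equal to 1. By (1), those of $[u_{ij}]$ are at most $C$. Also $\sum\|t_{ij}\|_2^2\le C$, and
$$\mathbb E\|T\|_1\le\|v\|\Big(\sum\|\xi_i\|_2^2\Big)^{1/2}\Big(\sum\|\eta_j\|_2^2\Big)^{1/2}=\|v\|\,n^{-1/2}.$$
Lemma 5, after rescaling, gives $|\mathfrak t(vu)|\le Cn^{-1/4}$ for every $n$. This contradiction proves the claim.

*Step 3: complete positivity.* Replace $N$ by $N^{op}$ if necessary. For large $L$, the map $w=\Theta_L$ then satisfies
$$\mathfrak t(w^*w)=\mathbf m_h\|w(h)\|_2^2>0.$$
Apply Steps 1 and 2 to the tame pair $(w,w^*)$, for which $t=w$. Passing again to the opposite algebra if necessary, we obtain a tame map $\Phi:M\to N$ with
$$\Phi(xy^*)=\mathbf m_h\,w(xh)w(yh)^*,\qquad\mathbf m_h\|\Phi(h)\|_2^2>0.$$
The first formula shows that $\Phi$ is completely positive.

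*Step 4: the homomorphism.* Let $\mathcal H=M\otimes_\Phi L_2(N)$ be the Stinespring bimodule. Put $\ell\zeta=1\otimes\zeta$, so that $\ell^*x\ell=\Phi(x)$. The commutant $P$ of the right $N$-action is a corner of $N\bar\otimes B(\ell_2)$, and it contains the image of $M$.

The element $e=\ell\ell^*\in P$ has finite trace, and $\operatorname{Tr}(heh^*e)=\|\Phi(h)\|_2^2$. So the averages $\sum\nu_n(h)heh^*$ converge in $L_2(P)$ to a nonzero positive element commuting with $M$. Take a nonzero spectral projection $p$ of this element with finite trace. Then $x\mapsto xp$ is the required homomorphism. ∎

## 6. Arbitrary injective targets

**Proposition 7.** *Suppose that $M$ has no nonzero injective direct summand. If $N$ is injective and $u:M\to N$, $v:N\to M$ are normal, then $\mathfrak t(vu)=0$.*

*Proof.* For tracial $N$ this follows from Proposition 6, since von Neumann subalgebras of tracial injective algebras are injective.

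In general, $v_*(M_*)$ is separable, so $v(y)=v(eye)$ for some σ-finite projection $e$. Compression by $e$ preserves row-domination. In each step below we may therefore assume that $N$ is σ-finite.

*Step 1: $\mathfrak t(v\mathcal F_L^\psi u)=0$ for every faithful normal state $\psi$.*

The core $N\rtimes_{\sigma^\psi}\mathbb R$ is semifinite and injective. Let $e^{\mathrm itK}$ be its canonical unitaries, and let $\mathbb T=\int\theta_s\,ds$ be the operator-valued weight of the dual action. The projection $p=1_{[0,L]}(K)$ has finite trace. For $y\in N$, Plancherel's formula gives
$$\mathbb T(pyp)=\int1_{[0,L]}(K-s)\,y\,1_{[0,L]}(K-s)\,ds=L\,\mathcal F_L^\psi(y).$$
Since $\mathbb T(p)=L$, the map $\mathbb T$ is bounded and normal on the corner cut by $p$. Thus $\mathcal F_L^\psi$ factors normally through a tracial injective algebra, and the tracial case applies.

*Step 2: $\mathfrak t(vu)=0$ if $u$ and $v$ are row-dominated.*

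Put $S=vu$ and fix a unital copy of $M_n$ in $M$. By Theorem 4, replacing $S$ by $x\mapsto S(xw)w^*$, with $w$ unitary, does not change $\mathfrak t(S)$. Averaging over an orthonormal basis of unitaries of $M_n$ gives
$$\mathfrak t(S)=\frac1n\sum_b\mathfrak t(S_b),\qquad S_b(x)=\sum_aS(xe_{ab})e_{ba}.$$
Relabel so that $|\mathfrak t(S_1)|\ge|\mathfrak t(S)|$. We factor $S_1=v_nu_n$ through $M_n(N)$ by
$$u_n(x)=\sum_ae_{1a}\otimes u(xe_{a1}),\qquad v_n(y)=\sum_av(y_{1a})e_{1a}.$$
The norm of $u_n$ and the row-domination constant of $v_n$ are bounded independently of $n$. Also $v_n$ is a right $M_n$-module map.

Average the states given by row-domination and by Lemma 1 with a faithful normal state. This yields a faithful normal state $\psi$ on $M_n(N)$ with
$$\|v_n(y)\|_2\le C\|\Delta^{1/2}\xi\|,\qquad\|v_n(y)\|_2\le C\big(\|\xi\|+n^{-1/2}\|\Delta^{1/2}\xi\|\big).$$
Here $\xi=y\psi^{1/2}$, and $\Delta$ is the modular operator of $\psi$. The map $\xi\mapsto v_n(y)$ extends to the domain of $\Delta^{1/2}$, and both bounds persist.

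Now
$$(y-\mathcal F_L^\psi y)\psi^{1/2}=\min(1,|\log\Delta|/L)\,\xi.$$
Use the first bound on the spectral part $\Delta\le1$ and the second on $\Delta>1$. Since $xe^{-x/2}\le1$ for $x\ge0$, we obtain
$$\|v_n(y-\mathcal F_L^\psi y)\|_2\le C(L^{-1}+n^{-1/2})\|y\|.$$
By Step 1,
$$|\mathfrak t(S)|\le|\mathfrak t(v_n(\mathrm{id}-\mathcal F_L^\psi)u_n)|\le C(L^{-1}+n^{-1/2}).$$
Let $L,n\to\infty$.

*Step 3: the general case.*

Lemma 2 gives $\overline{vu}=VU+D$. Since $\mathfrak t(\overline{vu})=\mathfrak t(vu)$, Step 2 gives $\mathfrak t(vu)=\mathfrak t(D)$.

We show that $D$ is harmonic. For $g\in G$ define an automorphism of $\mathcal N$ by $(\lambda_gr)_n(h)=r_n(gh)$. Fact 1 of §4 gives
$$\sum_g\mu(g)E(\lambda_gr)=E(r),\qquad\sum_g\mu(g)\hat v(\lambda_gr)g^*=\hat v(r).$$
The first identity forces $\lambda_g(s^\perp)\le s^\perp$ for every $g$, so $\lambda_g(s)=s$. Since $\lambda_g\hat u(x)=\hat u(xg)$, the second identity shows that $D$ is harmonic. Therefore
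$$\mathfrak t(vu)=\tau(D(1))=\tau\hat v(s\hat u(1)s).$$

This formula holds for every normal $u$, and neither $s$ nor $\hat v$ depends on $u$. Fix a faithful normal state $\psi$ on $N$, and apply the formula to $\mathcal F_L^\psi u$. By Step 1,
$$\tau\hat v\big(s\,\widehat{\mathcal F_L^\psi u}(1)\,s\big)=0.$$
The states $\psi_n=\nu_n\otimes\psi$ on $\ell_\infty(G,N)$ are faithful, and their modular groups act pointwise by $\sigma^\psi$. They define the state $\psi E$ on $\mathcal N$, whose support is $s$. Letting $L\to\infty$ and using (2), we get $\tau\hat v(s\hat u(1)s)=0$. ∎

**Proof of Theorem A.** Being a normal retract of $N$ passes to direct summands and to subalgebras with a normal conditional expectation. The properly infinite summand of $M$ is injective by Proposition 3. The finite type I summand is always injective.

Suppose the type II₁ summand is not injective. Then one of its tracial direct summands is not injective. That summand contains a unital copy of $R$, and it is the directed union of the subalgebras with separable predual that contain this copy. One of those subalgebras is not injective. Remove its largest injective direct summand.

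What remains is a nonzero normal retract of $N$ to which Proposition 7 applies. This gives $1=\mathfrak t(\mathrm{id})=0$, a contradiction. ∎

**Proof of Theorem C.** Suppose $M$ is a normal retract of the tracial algebra $\ell_\infty(N)$. Apply Proposition 6 and take a coordinate in which $p$ is nonzero. Since $M$ is a factor, the resulting homomorphism is injective, so $M\preceq N$.

Conversely, suppose $M$ or $M^{op}$ is a subfactor of $pM_k(N)p$. The trace-preserving expectation makes $M_*$ complemented in $M_k(N)_*$, which is isomorphic to a finite power of $N_*$.

Finally, if $M\preceq N\preceq M$, then each of $\ell_1(M_*)$ and $\ell_1(N_*)$ is isomorphic to a complemented subspace of the other. Each is isomorphic to its square. Pełczyński's method, as in [A], shows that they are isomorphic. The reverse implication follows from the first assertion. ∎

## 7. Proof of Theorem D

Let $P:B(H)\to M$ be a bounded projection. By cutting with central projections, we may assume that $M$ is properly infinite or of type II₁. Given a unital copy of $M_n$ in $M$, put
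$$P_n(T)=\iint_{U(n)^2}w^*P(wTw')w'^*\,dw\,dw'.$$
This is an $M_n$-bimodular projection onto $M$ with $\|P_n\|\le\|P\|$.

*The properly infinite case* is known, and we recall the argument. Take $e_{ab}=c_ac_b^*$, where the $c_a\in M$ are isometries with $\sum_{a\le n}c_ac_a^*=1$. Then $T\mapsto c_1^*P_n(c_1Tc_1^*)c_1$ is a projection onto $M$ whose $n$-th matrix amplification has norm at most $\|P\|$. A pointwise weak\* limit is a completely bounded projection, so $M$ is injective by [CS, P1].

*The type II₁ case* uses two known results.

- The complex interpolation midpoint of the row and column norms of a tuple $(x_i)$ in $B(H)$ is $\|\sum x_i\otimes\bar x_i\|_{\min}^{1/2}$ (Pisier [P1]). In particular, $x_i=a_i+b_i$ in $B(H)$ with
$$\Big\|\sum a_i^*a_i\Big\|^{1/2}+\Big\|\sum b_ib_i^*\Big\|^{1/2}\le2\Big\|\sum x_i\otimes\bar x_i\Big\|_{\min}^{1/2}.$$
- A finite von Neumann algebra is injective if $\|\sum_{i\le k}zw_i\otimes\overline{zw_i}\|_{\min}=k$ for all unitaries $w_1,\dots,w_k$ and all nonzero central projections $z$ (Connes, Haagerup [H2]).

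Let $\tau$ be a normal tracial state on $M$, and decompose a tuple $(x_i)$ in $M$ as above. Then $x_i=P_n(a_i)+P_n(b_i)$. Apply Lemma 1 to the $a_i$ and its mirror image to the $b_i$, and let $n\to\infty$. This gives
$$\sum\|x_i\|_2^2\le8\|P\|^2\Big\|\sum x_i\otimes\bar x_i\Big\|_{\min}.$$
Choose $\tau$ with $\tau(z)=1$, and let the $x_i$ run over the $k^l$ products of length $l$ in $zw_1,\dots,zw_k$. Then
$$k^l\le8\|P\|^2\Big\|\sum_{i\le k}zw_i\otimes\overline{zw_i}\Big\|_{\min}^l.$$
Taking $l$-th roots and letting $l\to\infty$ verifies the criterion. Hence $M$ is injective. ∎
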